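\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\bp{\begin{proof}}
\newcommand\ep{\end{proof}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\Z{\mathbb Z}
\newcommand\BB{\mathbb B}
\newcommand\G{\mathcal G}
\newcommand\CB{\mathcal B}
\newcommand\CE{\mathcal E}
\newcommand\CH{\mathcal H}
\newcommand\CU{\mathcal U}
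\newcommand\DD{\mathcal D}
\newcommand\g{\mathfrak g}
\newcommand\h{\mathfrak h}
\newcommand\ii{\mathfrak i}
\newcommand\vf{\varphi}
\newcommand\eps{\varepsilon}

\begin{document}

\title{From dual cocycles on Lie groups back to projective representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a real Lie group $G$, with any number of connected components, we describe all its Galois objects, and hence all its dual unitary $2$-cocycles. We prove that each of them is induced, along a continuous homomorphism $L\to G$ with discrete free Abelian kernel, from the projective representation of a Lie group $L$ whose twisted group von Neumann algebra is a type I factor. This extends to all Lie groups the description of twists known for finite groups. For an exponential group, we deduce that the Galois objects are parametrized by the adjoint orbits of triangular $r$-matrices with unimodular support. In particular, the connected $ax+b$ group has no nontrivial dual unitary $2$-cocycle.
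\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Twisting the coproduct of a group is one of the few general ways to produce locally compact quantum groups \cite{KV} outside the compact and discrete classes. At the formal level there is no obstruction: Drinfeld \cite{Dr} attached a twist to every skew-symmetric solution of the classical Yang--Baxter equation. At the analytic level one needs a \emph{dual unitary $2$-cocycle} on the group $G$, that is, a unitary $\Omega\in W^*(G\times G)$ such that
$$
(\Omega\otimes1)(\hat\Delta\otimes\iota)(\Omega)=(1\otimes\Omega)(\iota\otimes\hat\Delta)(\Omega),
$$
and much less is known.

The general framework is due to De Commer \cite{DC}. He showed that every \emph{$G$-Galois object}, a noncommutative analogue of a free and transitive action, gives rise to a locally compact quantum group. A dual cocycle defines a Galois object, which determines its cohomology class. To know all the twists of $G$, it is therefore enough to know all its Galois objects.

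One source of Galois objects is projective representation theory. Bieliavsky, Gayral, Neshveyev and Tuset \cite{BGNT1} proved that if the twisted group von Neumann algebra $W^*(G,\omega)$ is a type I factor, then its irreducible representation defines a Galois object. This has led to explicit dual cocycles for several families of semidirect products, in \cite{BGNT1}, in the work of Gayral and Marie \cite{GM} and in \cite{BGNT2}. These papers do not say how much the method misses. For instance, it quantizes $\R^*\ltimes\R$, while the case of the connected $ax+b$ group is posed as an open problem in \cite{BGNT1}.

For finite groups nothing is missed: every Galois object is induced from such a projective representation of a subgroup, by results of Wassermann, Movshev, Etingof--Gelaki and Davydov \cite{Wa1,Mo,EG,Da}. Abelian groups were treated by De Schreye \cite{DS}. For compact Lie groups there is the general theory of Landstad and Wassermann \cite{La,Wa1}, but a classification has been obtained only in low rank, notably for $SU(2)$ \cite{Wa2}; see the survey \cite{NY}. The parallel problem for complex algebraic groups is solved by Gelaki in the connected nilpotent case \cite{Ge1}, with partial results in the solvable case \cite{Ge2}.

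Here we treat an arbitrary real Lie group $G$. We show in Theorem \ref{main} that its Galois objects are exactly the algebras
$$
\big\{f\in L^\infty(G,B(\CH_\omega)) : f(g\,p(l))=\pi_\omega(l)^*f(g)\,\pi_\omega(l),\ \forall l\in L\big\},
$$
where $p:L\to G$ is a continuous homomorphism of Lie groups, $W^*(L,\omega)$ is a type I factor and $\pi_\omega$ is its irreducible representation. The only change from the finite case is that $p$ need not be a closed embedding, and this change is necessary precisely when $G$ contains a two-dimensional torus. For exponential groups we obtain an analytic counterpart of Drinfeld's theorem, in which only the $r$-matrices with unimodular support survive. This settles negatively the problem of twisting the connected $ax+b$ group.

The proof has two parts. In Section \ref{SS} we show that a Galois object of a semisimple group is never a factor. The argument rescales central sequences, and it relies on Connes' theory of injective factors \cite{Co} and on a von Neumann algebraic form of the Miyashita--Ulbrich action of Hopf--Galois theory. Section \ref{GEN} is an induction on the dimension, modelled on Mackey's analysis of Abelian normal subgroups. Its new feature is the control of noncommutative tori: we prove that a maximal torus is central in the identity component modulo inner automorphisms, and that it is the only obstruction to being of type I.

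\section{Generalities}

\subsection{Notations}

Lie groups are real and second countable; they may be disconnected or discrete. Von Neumann algebras have separable preduals. We write $G^\circ$ for the identity component of $G$, $\g$ for its Lie algebra, $Z_G(S)$ for a centralizer and $[g,h]:=ghg^{-1}h^{-1}$. The last term of the lower central series of $\g$ is $\g^\infty$, and $G^\infty$ is the corresponding analytic subgroup. Tori are compact and connected. We use the following classical facts (for the first two, see \cite[Chapter XV]{Ho}).

\begin{enumerate}
\item[(L1)] The maximal compact subgroups $K$ of $G^\circ$ are connected and conjugate. Equivariantly for conjugation by $K$, the manifold $G^\circ$ is the product of $K$ with a linear representation. Hence the maximal tori $T$ are conjugate, $\pi_1(T)\to\pi_1(K)=\pi_1(G^\circ)$ is onto, and $Z_{G^\circ}(S)$ is connected for every torus $S$. In particular, if $C$ is an open subgroup of $Z_G(S)$, then $\pi_0(C)$ embeds into $\pi_0(G)$.
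\item[(L2)] Let $A$ be a closed normal subgroup which is a torus or a vector group. Every torus of $G/A$ is the isomorphic image of a torus of $G$, and maximal tori are mapped onto maximal tori.
\item[(L3)] For a torus $S$, the measurable cohomology group $H^2(S,\T)$ is trivial.
\end{enumerate}

A \emph{$G$-algebra} is a von Neumann algebra with a continuous action of $G$, always denoted by $\beta$. It is a \emph{$G$-factor} if it is a factor. For $\xi\in C_c(G)$ we put $\beta_\xi(x):=\int\xi(g)\beta_g(x)\,dg$. The canonical unitaries of a crossed product are denoted by $\lambda_g$.

\subsection{Galois objects}

Let $N$ be an ergodic and integrable $G$-algebra. Let $\vf$ be the weight given by $\vf(a)1=\int\beta_g(a)dg$, with GNS map $\Lambda:\mathfrak N_\vf\to\CH$. Following \cite{DC}, $N$ is a \emph{Galois object} if the isometry
\begin{equation}\label{GM}
\G:\CH\otimes\CH\to L^2(G)\otimes\CH,\qquad \G(\Lambda(a)\otimes\zeta)(g)=\beta_g(a)\zeta,
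\end{equation}
is onto. We call a $G$-algebra $N$ \emph{principal} if $N\rtimes G$ is a type I factor. We say that $(G,\omega)$, with $\omega\in Z^2(G,\T)$, is \emph{of central type} if $W^*(G,\omega)$ is a type I factor. We then denote by $(\pi_\omega,\CH_\omega)$ the irreducible projective representation contained in the $\omega$-regular one. We need three results from \cite[Propositions 2.1, 2.7 and Theorem 2.4]{BGNT1}.

\begin{enumerate}
\item[(G1)] An ergodic and integrable $G$-algebra is a Galois object if and only if it is principal.
\item[(G2)] Two dual unitary $2$-cocycles are cohomologous if and only if their Galois objects $W^*(\hat G,\Omega)$ are isomorphic.
\item[(G3)] The map $[\omega]\mapsto(B(\CH_\omega),\Ad\pi_\omega)$ is a bijection from the classes of central type onto the isomorphism classes of Galois objects which are type I factors.
\end{enumerate}

\subsection{Induction along a homomorphism}

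Two $G$-algebras are (Morita) \emph{equivalent}, written $N\sim N_1$, if they are the corners of a $G$-algebra by two invariant projections of central support $1$. This equivalence relation preserves the center and the property of being of type I, and it is compatible with crossed products.

We use the imprimitivity theorem in the following form. Let $Q$ be an $E$-algebra and let $F$ be a closed normal subgroup of $E$. If $Q$ contains a unital $F$-equivariant copy of $L^\infty(F)$, then
\begin{equation}\label{free}
Q\rtimes F\sim Q^F\quad\text{as $E$-algebras}.
\end{equation}
Indeed, for an integrable action the crossed product is represented normally on $L^2(Q)$, with image $J(Q^F)'J$, and this representation is faithful for an action of the above kind (see \cite{NT} and \cite[Section 5]{Va}). The canonical implementation of $E$ gives the equivariance.

Let $p:L\to G$ be a continuous homomorphism and $M$ an $L$-algebra. On $L^\infty(G)\bar\otimes M$, let $G$ act by left translations and let $L$ act diagonally, through right translations on the first factor. We get two $G$-algebras:
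$$
\Ind_pM:=(L^\infty(G)\bar\otimes M)^L,\qquad
p_*M:=(L^\infty(G)\bar\otimes M)\rtimes L=\Ind_p\big(M\bar\otimes B(L^2(L))\big).
$$
For the inclusion of a closed subgroup we write $\Ind_L^G$.

\begin{lemma}\label{push}
\begin{enumerate}
\item We have $(p_*M)^G=M\rtimes L$ and $(p_*M)\rtimes G\cong B(L^2(G))\bar\otimes(M\rtimes L)$. Thus $p_*M$ is principal if and only if $M$ is.
\item For $q:G\to G'$, we have $q_*p_*M\sim(qp)_*M$.
\item If $p$ is a closed embedding, then $p_*M\sim\Ind_L^GM$.
\item If $p$ is onto with kernel $F$, then $p_*M\sim M\rtimes F$ as $L$-algebras. If moreover $M$ contains a unital $F$-equivariant copy of $L^\infty(F)$, then $p_*M\sim M^F$ as $G$-algebras.
\end{enumerate}
\end{lemma}
\bp
(1) The first formula follows from the second expression of $p_*M$. For the other one, cross first by $G$. This gives $B(L^2(G))\bar\otimes M$, and $L$ acts on the first factor through a unitary representation.

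(2) We have $q_*p_*M=(L^\infty(G'\times G)\bar\otimes M)\rtimes(G\times L)$. Apply \eqref{free} to $G$, then cross by $L$.

(3) Apply \eqref{free} to $L$, using a Borel section of $G\to G/L$.

(4) Let $F\times L$ act on $L^\infty(L)\bar\otimes M$, with $F$ acting by left translations. Applying \eqref{free} to $F$, we see that the crossed product is equivalent to $p_*M$. Applying it to $L$, we get $M\rtimes F$. Under the extra assumption, the $L$-algebra $L^\infty(G)\bar\otimes M\cong\Ind_F^LM$ contains $\Ind_F^LL^\infty(F)=L^\infty(L)$. Hence $p_*M\sim\Ind_pM\cong M^F$.
\ep

\begin{lemma}\label{corner}
Every principal $G$-algebra is equivalent to a Galois object, unique up to isomorphism. If $M$ is an $L$-Galois object, then $\Ind_pM$ is the Galois object equivalent to $p_*M$.
\end{lemma}
\bp
Let $M$ be principal and let $e$ be a minimal projection of $M\rtimes L=(p_*M)^G$. The algebra $p_*M$ is principal, and it is integrable since it contains $L^\infty(G)$. The central support of $e$ is invariant, hence central in the crossed product, hence equal to $1$. By (G1), $e(p_*M)e$ is a Galois object equivalent to $p_*M$. The case $p={\rm id}$ gives existence.

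Suppose that two Galois objects are the corners $eQe$ and $fQf$ of an equivalence. We may assume $e+f=1$. Then $Q$ is integrable and principal. So $J(Q^G)'J$, being a normal image of $Q\rtimes G$, is a factor. The projections $e$ and $f$ are minimal in the factor $Q^G$, so they are equivalent there. This proves uniqueness.

In particular, if $M$ is a Galois object, then $M\cong e(M\bar\otimes B(L^2(L)))e$, so that $\Ind_pM\cong e(p_*M)e$.
\ep

\begin{proposition}\label{trans}
Every principal $G$-algebra is of the form $\Ind_H^GM$, where $H$ is a closed subgroup and $M$ is a principal $H$-factor. The pair $(H,M)$ is unique up to conjugation.
\end{proposition}
\bp
By Takesaki's theorem on induced actions \cite[Theorem 10.5]{Ta} and Lemma \ref{push}, it is enough to show that the action on the center $L^\infty(X,\mu)$ is essentially transitive. We may assume that the algebra is a Galois object. For central $z,z'$, the operator $\G(z\otimes z')\G^*$ is the multiplication by $g\mapsto\beta_g(z)z'$. Hence $\mu\times\mu$ has the same null sets as the image of $dg\times\mu$ under $(g,x)\mapsto(g^{-1}x,x)$. So the orbit equivalence relation is conull in $X\times X$, and by Fubini's theorem some orbit is conull.
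\ep

\subsection{Inner automorphisms}

Let $N$ be a $G$-factor. We denote by $I$, or $I_N$, the normal subgroup of those $g\in G$ for which $\beta_g$ is inner. It need not be closed. By Yamabe's theorem \cite{Ya}, its identity path component is an analytic subgroup, whose Lie algebra is an ideal $\ii$ of $\g$.

\begin{lemma}\label{comm}
If $[g,\exp tY]\in I$ for all $t\in\R$, then $(\Ad g-1)Y\in\ii$. Moreover, $[\bar I,G^\circ]\subset I$.
\end{lemma}
\bp
The first claim follows by differentiation. It gives $(\Ad g-1)\g\subset\ii$ for $g\in I$, hence for $g\in\bar I$. Since $\ii$ is an ideal, we get $[g,\exp Y]=\exp((\Ad g)Y)\exp(-Y)\in I$.
\ep

Let $S\subset I$ be a torus. By (L3), its action is implemented by a continuous representation $u:S\to U(N)$. For $g\in Z_G(S)$, the map $s\mapsto\beta_g(u_s)u_s^*$ is a character, which depends continuously on $g$. Therefore
$$
C_G(S):=\{g\in Z_G(S):\beta_g(u_s)=u_s,\ \forall s\in S\}
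$$
is open in $Z_G(S)$ and contains $Z_{G^\circ}(S)$. Both $I$ and $C_G(S)$ depend only on the equivalence class of $N$.

The next lemma replaces the semidirect product $\hat S\rtimes G$ when a torus $S$ is normal only modulo $I$.

\begin{lemma}\label{cover}
Let $S\subset G$ be a torus and $\phi:\pi_0(G)\to\Aut(S)$ a homomorphism such that $gsg^{-1}\in\phi_g(s)I$ for all $g\in G$, $s\in S$. Then
$$
\tilde G:=\{(g,\theta)\in G\times\Aut(N\rtimes S):\ \theta|_N=\beta_g,\ \ \theta(\lambda_s)\in N\lambda_{\phi_g(s)},\ \forall s\in S\}
$$
is a Lie group, and $\tilde G\to G$ is a surjective covering. Its kernel is $\hat S$, acting by the dual action.
\end{lemma}
\bp
Given $g$, choose Borel unitaries $w_s\in N$ with $\beta_{gsg^{-1}}=\Ad w_s\circ\beta_{\phi_g(s)}$. Then $s\mapsto w_s\lambda_{\phi_g(s)}$ is a projective representation, and by (L3) we may assume that it is a continuous representation. This is a cocycle conjugacy, so $\beta_g$ extends to an automorphism $\theta$ with $\theta(\lambda_s)=w_s\lambda_{\phi_g(s)}$. For $g=e$ the $w_s$ are scalars, so the kernel is $\hat S$. Finally, $\tilde G$ is a closed subgroup of a Polish group. Hence $\tilde G\to G$ is open and its countable kernel is discrete.
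\ep

\section{The semisimple case}\label{SS}

The aim of this section is the following result.

\begin{theorem}\label{semisimple}
If $\g$ is semisimple and nonzero, then there is no principal $G$-factor.
\end{theorem}

By Lemma \ref{corner}, we may assume, for a contradiction, that $N\subset B(\CH)$ is a Galois object and a factor.

First, \emph{$N$ is not of type I}. Otherwise $N\rtimes G\cong N\bar\otimes W^*(G,\omega)$ for some $\omega$, so $W^*(G,\omega)$ is a factor. The restriction to $G^\circ$ of the $\omega$-regular representation lifts uniquely to a representation of the universal cover. The Casimir element is invariant under $\Aut(\g)$, so it defines a self-adjoint operator affiliated with the center of $W^*(G,\omega)$. But this is a differential operator of order two on a line bundle over $G$, hence not a scalar.

Consequently $N$ has nontrivial central sequences. We shall choose one which varies as slowly as possible under $G$, and then construct a slower one.

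\subsection{The canonical coaction}

Let $U_g$ be the canonical implementation of $\beta_g$ and let $\sigma_t=\Ad\nabla^{it}$ be the modular group of $\vf$. Since $\vf\circ\beta_g$ is proportional to $\vf$, the actions $\sigma$ and $\beta$ commute, and so do $\nabla^{it}$ and $U_g$. Put
$$
\delta(x):=\G(1\otimes x)\G^*,\qquad x\in B(\CH).
$$
From \eqref{GM} we get $\delta(yU_g)=\lambda_g\otimes yU_g$ for $y\in N'$. By ergodicity, the elements $yU_g$ span a $\sigma$-weakly dense subalgebra of $B(\CH)$. Hence $f\cdot x:=(f\otimes\iota)\delta(x)$ makes $B(\CH)$ a contractive module over the Fourier algebra $A(G)$, with $f\cdot(yU_g)=f(g)yU_g$. Since $\delta(N)$ commutes with $1\otimes N'$, the algebra $N$ is a submodule.

For $f,f_1,f_2\in C_c^\infty(G)$ and $x,y\in N$, we have
\begin{gather}
(f\cdot x)^*=\bar{\check f}\cdot x^*,\qquad \sigma_t(f\cdot x)=f\cdot\sigma_t(x),\qquad
\beta_g(f\cdot x)=f(g^{-1}\,\cdot\,g)\cdot\beta_g(x),\label{mod}\\
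f\cdot\big((f_1\cdot x)(f_2\cdot y)\big)=(F\otimes\iota)\big(\delta(x)_{13}\delta(y)_{23}\big),\qquad F(g,h):=f(gh)f_1(g)f_2(h),\label{prod}
\end{gather}
where $\check f(g)=f(g^{-1})$ and $F\in C_c^\infty(G\times G)\subset A(G\times G)$. Indeed, these formulas make sense on $B(\CH)$, are normal in each variable and are obvious on $N'U_g$.

We say that $x\in N$ is \emph{supported} in a compact set $E\subset G$ if $f\cdot x=x$ whenever $f\in C_c^\infty(G)$ equals $1$ near $E$. By \eqref{mod} and \eqref{prod}, supports are inverted by the adjoint, multiplied in products, conjugated by $\beta$ and preserved by $\sigma$. Also, $f\cdot x$ is supported in the support of $f$.

Fix a Euclidean norm on $\g$, with closed unit ball $\BB$, and let $d:=\dim G$. For $\chi\in C_c^\infty(\g)$ and small $\eps>0$, define $\chi^\eps\in C_c^\infty(G)$, supported near $e$, by $\chi^\eps(\exp\eps Y):=\chi(Y)$.

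\begin{lemma}\label{sob}
There is $c>0$ such that $\|\chi^\eps\|_{A(G)}\le cR^{2d}\|\chi\|_{C^{2d}}$ whenever $R\ge1$, $\chi$ is supported in $R\BB$ and $cR\eps\le1$.
\end{lemma}
\bp
By rescaling we may take $R=1$. We work in the unimodular group $G^\circ$. Let $\mathcal L\ge0$ be a right-invariant Laplacian, with heat kernel $h_s$. We have $\|h_s\|_2=O(1+s^{-d/4})$ by \cite[Chapter V]{VSC}. Write $\chi^\eps=k*u$, where
$$
k:=\frac1{(d-1)!}\int_0^\infty t^{d-1}e^{-t}h_{\eps^2t}\,dt,\qquad u:=(1+\eps^2\mathcal L)^d\chi^\eps.
$$
Then $\|k\|_2=O(\eps^{-d/2})$, $\|u\|_2=O(\eps^{d/2}\|\chi\|_{C^{2d}})$ and $\|k*u\|_{A(G)}\le\|k\|_2\|u\|_2$.
\ep

The lemma applies equally to $G\times G$.

\subsection{Central sequences}

Let $N(\eps)$ be the space of elements of $N$ supported in $\exp(\eps\BB)$ and with $\sigma$-spectrum in $[-\eps,\eps]$. For $x\in N$, put
$$
\ell(x):=\sup_{Y\ne0}\frac{\|\beta_{\exp Y}(x)-x\|}{|Y|}\in[0,\infty].
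$$
Let $\DD$ be the span of the elements $\beta_\xi(a)$, with $\xi\in C_c^\infty(G)$ and $a\in\mathfrak N_\vf$. It is $\sigma$-weakly dense in $N$, it is contained in $\mathfrak N_\vf$, and $\ell$ is finite on it. Viewing vectors as operators defined on $\C$, we have
\begin{equation}\label{slice}
\beta_\xi(a)=(\bar\xi^{\,*}\otimes1)\,\G\,(\Lambda(a)\otimes1).
\end{equation}
We fix a free ultrafilter $\CU$ on $\mathbb N$ and a faithful normal state $\psi$ on $N$, and we put $\|x\|_\psi:=\psi(x^*x)^{1/2}$.

\begin{lemma}\label{rellich}
Let $x=(x_n)$ be a bounded sequence with $x_n\in N(\eps_n)$ and $\eps_n\to0$. Then $\|x_na-ax_n\|\to0$ for $a\in\DD\cup\DD^*$. In particular, the weak limit of $x_n$ along $\CU$ is a scalar $\tau(x)$. If $\ell(x_n)$ is bounded, the convergence is strong.
\end{lemma}
\bp
Take $\chi\in C_c^\infty(\g)$ equal to $1$ near $\BB$. For $f\in C_c^\infty(G)$, the element
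$$
f\cdot x_n-f(e)x_n=\big((f-f(e))\chi^{\eps_n}\big)\cdot x_n
$$
tends to $0$ in norm by Lemma \ref{sob}. By density, $\|f\cdot x_n-f(e)x_n\|\to0$ for all $f\in A(G)$. The same holds for $x_n^*$ and $x_nx_n^*$. Taking $f=\langle\xi,\lambda(\cdot)\xi\rangle$ and expanding the square, we get
$$
\big\|(\xi^*\otimes1)(\delta(x_n)-1\otimes x_n)\big\|\to0,\qquad\forall\xi\in L^2(G).
$$
Multiplying on the right by $\G(\Lambda(a)\otimes1)$ and using \eqref{slice}, we obtain the first claim for $\DD$. For $\DD^*$, use $x_n^*$.

For the last claim we may assume $\tau(x)=0$. Let $a\in\DD$ and $c_n:=x_n^*a$. The vectors $\Lambda(c_n)=x_n^*\Lambda(a)$ are bounded and tend weakly to $0$. Hence, for $\zeta\in\CH$,
$$
\beta_\xi(c_n)^*\zeta=(\Lambda(c_n)^*\otimes1)\,\G^*(\bar\xi\otimes\zeta)
$$
tends to $0$ in norm. Since $\ell(c_n)$ is bounded, $\beta_\xi(c_n)$ approximates $c_n$ uniformly in $n$ when $\xi$ runs through an approximate unit. So $a^*x_n\to0$ strongly, and then $x_na^*\to0$ strongly. As $\DD^*\CH$ is total, we are done.
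\ep

For small $\eps>0$, define
\begin{equation}\label{kappa}
\kappa(\eps):=\inf\big\{\ell(x):\ x\in N(\eps),\ \|x\|\le1,\ \|x-\psi(x)\|_\psi\ge\tfrac1{30}\big\}.
\end{equation}

\begin{lemma}
The number $\kappa(\eps)$ is finite, and it tends to infinity as $\eps\to0$.
\end{lemma}
\bp
The second claim follows from Lemma \ref{rellich}. For the first, let $x_i\in N$ and $y_i\in N'$. The operator $\G(\sum x_i\otimes y_i)\G^*$ is the multiplication by the strongly continuous function $g\mapsto\sum\beta_g(x_i)y_i$. Hence $\|\sum x_iy_i\|\le\|\sum x_i\otimes y_i\|_{\min}$, so $N$ is injective \cite{EL}. An injective factor which is not of type I absorbs the hyperfinite II$_1$ factor tensorially \cite{Co,Ha}. This tensor factor provides unitaries $u_n\in N$ which tend weakly to $0$, asymptotically commute in norm with every normal functional, and satisfy $\sigma_t(u_n)-u_n\to0$ strongly.

Since $\G$ commutes with $1\otimes N'$, it is an infinite matrix over $N$, so $\delta(u_n)-1\otimes u_n\to0$ strongly. Choose a state $f\in A(G)\cap C_c^\infty(G)$ supported in $\exp(\frac\eps2\BB)$, and a probability density $k$ on $\R$ with Fourier transform supported in $[-\eps,\eps]$. Then $x_n:=\int k(t)\sigma_t(f\cdot u_n)dt$ is a contraction and $x_n-u_n\to0$ strongly. For a large $n$ and a smooth probability density $\xi$ supported close enough to $e$, the element $\beta_\xi(x_n)$ is admissible in \eqref{kappa}, and $\ell(\beta_\xi(x_n))<\infty$.
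\ep

\subsection{The rescaled algebra}

Fix a sequence $\eps_n\to0$ and put $\kappa_n:=\kappa(\eps_n)$. In the norm ultrapower of $N$ along $\CU$, let $\CB_0$ be the unital $*$-algebra of classes of bounded sequences $(x_n)$ such that, for some $R\ge1$ and all large $n$,
$$
x_n\in N(R\eps_n)\quad\text{and}\quad\ell(x_n)\le R\kappa_n.
$$
Let $\CB$ be its closure. The functional $\tau$ of Lemma \ref{rellich} extends to a state on $\CB$. We put $\|x\|_2:=\tau(x^*x)^{1/2}$ and call $x$ \emph{constant} if $\|x-\tau(x)\|_2=0$. By \eqref{kappa}, $\CB$ contains a nonconstant element.

Let $\mathbf G$ be the group of relatively compact sequences in $G^\circ$, modulo equality on a set of $\CU$. Let $\mathbf G_0$ be the kernel of the limit map $\mathbf G\to G^\circ$, $g\mapsto g_\infty$. The group $\mathbf G$ acts on $\CB$ termwise. It preserves $\tau$, because $\psi\circ\beta_{g_n}$ converges in norm. We let $G^\circ$ act on the Euclidean space $V:=\g^*\times\R\times\g$ by the coadjoint, trivial and adjoint actions.

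\begin{lemma}\label{limit}
\begin{enumerate}
\item The state $\tau$ is a trace.
\item The only $\mathbf G_0$-invariant vectors of $L^2(\CB,\tau)$ are the scalars.
\item For $x\in\CB_0$ and $\chi\in C_c^\infty(\g)$ equal to $1$ near $R\BB$, the formula
$$
\gamma_{(\mu,t,Y)}(x)_n:=\beta_{\exp(Y/\kappa_n)}\,\sigma_{t/\eps_n}\big((e^{i\mu}\chi)^{\eps_n}\cdot x_n\big)
$$
defines a point-norm continuous action of $V$ on $\CB$. For $g\in\mathbf G$ and $v\in V$, we have $\beta_g\gamma_v=\gamma_{g_\infty v}\beta_g$.
\end{enumerate}
\end{lemma}

We do not claim that $\gamma$ preserves $\tau$.

\bp
(1) Take a nonzero $a=\beta_\xi(a_0)\in\DD$, with $a_0$ in the Tomita algebra of $\vf$. Then $a$ is in the Tomita algebra and $\sigma_{-i/2}(a)\in\DD$. For $x\in\CB_0$, the condition on the spectrum gives $\|\sigma_{-i/2}(x_n)-x_n\|\to0$. The identity $\|\Lambda(c^*)\|=\|\nabla^{1/2}\Lambda(c)\|$, for $c=ax_na^*$, reads
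$$
\|ax_n^*\Lambda(a^*)\|=\|\sigma_{-i/2}(a)\,\sigma_{-i/2}(x_n)\,\nabla^{1/2}\Lambda(a^*)\|.
$$
By Lemma \ref{rellich}, the two sides tend to $\|x^*\|_2\|\Lambda(aa^*)\|$ and to $\|x\|_2\|\nabla^{1/2}\Lambda(aa^*)\|$. Hence $\|x^*\|_2=\|x\|_2$.

(2) Otherwise, by approximating an invariant unit vector orthogonal to $1$, we find $x\in\CB_0$ with $\tau(x)=0$ and ${\rm Re}\,\tau(x^*\beta_g(x))\ge1/2$ for all $g\in\mathbf G_0$. For every probability density $\xi\in C_c^\infty(G)$, Lemma \ref{rellich} shows that $\beta_\xi(x_n)\to0$ strongly, so that $\int\xi(g)\psi(x_n^*\beta_g(x_n))dg\to0$. Hence the distance from $e$ to the set $\{g:{\rm Re}\,\psi(x_n^*\beta_g(x_n))\le1/4\}$ tends to $0$ along $\CU$. Nearest points of these sets define an element of $\mathbf G_0$ which violates the inequality.

(3) We start with $\mu\in\g^*$. The maps $\gamma_\mu$ do not depend on $\chi$, they commute with the adjoint, and $\gamma_\mu\gamma_\nu=\gamma_{\mu+\nu}$. By \eqref{mod} and Lemma \ref{sob}, for $f=(e^{i\mu}\chi)^{\eps_n}$ and $|Y|\le1$ we have
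$$
\|\beta_{\exp Y}(f\cdot x_n)-f\cdot\beta_{\exp Y}(x_n)\|=O(|Y|),
$$
uniformly in $n$. Since $\kappa_n\to\infty$, it follows that $\gamma_\mu$ preserves $\CB_0$ and commutes with $\gamma_Y$. By \eqref{prod} and Lemma \ref{sob} for $G\times G$, the defect of multiplicativity of $\gamma_\mu$ at rank $n$ is controlled by the $C^{4d}$-norm of
$$
(Y,Z)\mapsto\Big(e^{i\mu(\log(\exp\eps_nY\exp\eps_nZ))/\eps_n}-e^{i\mu(Y+Z)}\Big)\chi(Y)\chi(Z),
$$
which tends to $0$. So $\gamma_\mu$ is a $*$-homomorphism. The $n$-th term of $(x^*x)^m$ lies in $N(3mR\eps_n)$ for large $n$. Hence Lemma \ref{sob} gives $\|\gamma_\mu(x)\|^{2m}\le O(m^{2d})\|x\|^{2m}$, and $\gamma_\mu$ is contractive. Continuity in $\mu$ also follows from Lemma \ref{sob}.

Continuity in $t$ and in $Y$ follows from the bounds on the spectrum and on $\ell$. The latter bound also gives $\gamma_Y\gamma_Z=\gamma_{Y+Z}$, since $\exp(Y/\kappa_n)\exp(Z/\kappa_n)$ and $\exp((Y+Z)/\kappa_n)$ differ by $O(\kappa_n^{-2})$. The covariance relation follows from \eqref{mod}.
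\ep

We now express the minimality of $\kappa_n$. Fix a probability density $k=k_1\otimes k_2\otimes k_3$ on $V$ with the following properties. The densities $k_1$ and $k_2$ are Schwartz functions, with Fourier transforms supported in $\frac12\BB$ and in $[-1,1]$. The density $k_3\in C_c^\infty(\g)$ satisfies $\|\partial_Yk_3\|_1\le|Y|/4$. Put $\gamma_k:=\int k(v)\gamma_v\,dv$.

\begin{lemma}\label{gap}
For every contraction $z\in\CB$, we have $\|\gamma_k(z)-\tau(\gamma_k(z))\|_2\le1/30$.
\end{lemma}
\bp
We may assume $z\in\CB_0$ and $\|z\|<1$. With $\hat k_1:=\int k_1(\mu)e^{i\mu}d\mu$, the element $\gamma_k(z)$ is represented by
$$
z_n':=\int k_3(Y)\,\beta_{\exp(Y/\kappa_n)}(z_n'')\,dY,\qquad\text{where}\quad z_n'':=\int k_2(t)\,\sigma_{t/\eps_n}\big(\hat k_1^{\,\eps_n}\cdot z_n\big)\,dt.
$$
Since $\gamma$ is isometric, $\|z_n''\|\le1$ on a set of $\CU$. Since $\kappa_n\to\infty$, we have $z_n'\in N(\eps_n)$ for large $n$. In the coordinates $\exp(Y/\kappa_n)$, the right-invariant vector field defined by $Z\in\g$ is $\kappa_n(\partial_Z+O(|Z|/\kappa_n))$, locally in $C^1$. Integration by parts gives $\ell(z_n')\le(\frac14+o(1))\kappa_n\|z_n''\|$. By \eqref{kappa}, we must have $\|z_n'-\psi(z_n')\|_\psi<1/30$ on a set of $\CU$.
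\ep

\subsection{Slowly varying elements}

The next lemma is where we use that $\g=[\g,\g]$. Spectra are now Arveson spectra for $\gamma$.

\begin{lemma}\label{slow}
For every $\eta>0$, there is a nonconstant element of $\CB$ with spectrum in the ball of radius $\eta$ around $0$.
\end{lemma}
\bp
Suppose not. The elements with compact spectrum of diameter at most $\eta/2$ span a dense subspace, so one of them, say $x$, is nonconstant. If $g_\infty$ is close enough to $e$, then $x^*\beta_g(x)$ has spectrum in the ball of radius $\eta$, and is therefore constant. Pass to the finite von Neumann algebra defined by $\tau$. Taking $g=e$, we see that $x$ is a nonzero multiple of a unitary there. Hence $\beta_g(x)\in\C x$ whenever $g_\infty$ is close to $e$. These $g$ generate $\mathbf G$, so $\mathbf G$ acts on $\C x$ by a character.

Choose $h_1,\dots,h_m\in G^\circ$ with $\g=\sum(\Ad h_j-1)\g$. The map $(g_j)\mapsto\prod[h_j,g_j]$ is a submersion at the identity, so $\mathbf G_0$ lies in the commutator subgroup of $\mathbf G$. Thus $x$ is $\mathbf G_0$-invariant, which contradicts Lemma \ref{limit}(2).
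\ep

Such an element may have a very small ratio $\|x\|_2/\|x\|$. We correct this by a random sum.

\begin{proof}[Proof of Theorem \ref{semisimple}]
Take $x$ as in Lemma \ref{slow}. We may assume that $x=x^*$. By Lemma \ref{limit}(2), there is $g\in\mathbf G_0$ with $\|x-\beta_g(x)\|_2\ne0$. Replacing $x$ by this difference, we get $\tau(\gamma_v(x))=0$ for all $v$, because $\mathbf G_0$ commutes with $\gamma$. After applying some $\gamma_v$ and normalizing, we have
$$
\tau(x)=0,\qquad\|x\|_2=1,\qquad\sup_v\|\gamma_v(x)\|_2\le2.
$$
Bernstein's inequality, applied to $v\mapsto\gamma_v(x)\in L^2(\CB,\tau)$, gives $\|\gamma_v(x)-x\|_2\le2\eta|v|$. Hence the $\mathbf G_0$-invariant quadratic form
$$
\CE(z):=\int k(v)\,\|\gamma_v(z)-z\|_2^2\,dv
$$
satisfies $\CE(x)\le c\eta^2$, where $c$ depends only on $k$.

The closed convex hull in $L^2(\CB,\tau)$ of the $\mathbf G_0$-orbit of $x^2$ contains an invariant vector, which must be $1$. So there are finitely many $y_j=t_j^{1/2}\beta_{g_j}(x)$, with $g_j\in\mathbf G_0$, $t_j\ge0$ and $\sum t_j=1$, such that $\|\sum y_j^2\|_2^2\le2$. Let $y:=\sum\pm y_j$, with independent uniform signs. Since $|\tau(y_iy_jy_iy_j)|\le\tau(y_i^2y_j^2)$, the expectations satisfy
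$$
\mathbb E\,\tau(y^2)=1,\qquad\mathbb E\,\tau(y^4)\le3\Big\|\sum y_j^2\Big\|_2^2\le6,\qquad\mathbb E\,\CE(y)\le c\eta^2.
$$
Hence, for some choice of signs,
$$
\tau(y^2)-\frac{\tau(y^4)}{24}-\frac{\CE(y)}{4c\eta^2}\ge\frac12.
$$
Dividing this $y$ by $\|y\|_2$, we get $\tau(y)=0$, $\tau(y^2)=1$, $\tau(y^4)\le48$ and $\CE(y)\le4c\eta^2$.

Let $F(t):=\max(-14,\min(t,14))$ and $z:=F(y)/14$. Since $|t-F(t)|\le t^2/14$, we have $\|y-F(y)\|_2<1/2$, so $\|z-\tau(z)\|_2\ge1/28$. A $1$-Lipschitz function acts on self-adjoint elements as a contraction for a tracial $2$-norm. Therefore $\|\gamma_k(z)-z\|_2^2\le\CE(z)\le4c\eta^2$. For small $\eta$, the contraction $z$ contradicts Lemma \ref{gap}.
\end{proof}

\section{Galois objects of arbitrary Lie groups}\label{GEN}

\subsection{Dual extensions}

Let $N$ be a principal $G$-factor, $A\subset G$ a closed Abelian subgroup and $P:=N\rtimes A$. A \emph{dual extension} for $A$ is an extension of Lie groups
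$$
1\to\hat A\to\tilde G\xrightarrow{\ q\ }G\to1,
$$
together with an action of $\tilde G$ on $P$ which extends the dual action of $\hat A$ and restricts to $\beta\circ q$ on $N$. If $A$ is normal, we can take $\tilde G=\hat A\rtimes G$, with $G$ acting by $\Ad\lambda_g$. Lemma \ref{cover} gives other examples. The notations of the next lemma are kept throughout this section.

\begin{lemma}\label{dual}
For a dual extension, we have $P=\Ind_D^{\tilde G}M$ with $M$ a principal $D$-factor. The homomorphism $p:=q|_D$ has dense image, and $N\sim p_*M$. Put $X:=\tilde G/D$.

If $\tilde G^\circ$ centralizes $\hat A$, put $G_1:=\hat A\tilde G^\circ$ and $D_1:=D\cap G_1$. Then $\hat AD_1$ is dense in $G_1$ and $[G_1,G_1]\subset\overline{[D_1,D_1]}$. Moreover, $X=G_1/D_1$ is an Abelian Lie group in which $\hat A$ has dense image.
\end{lemma}
\bp
The algebra $P$ contains $W^*(A)=L^\infty(\hat A)$, and $P^{\hat A}=N$. By Lemma \ref{push}, $q_*P\sim N$ and $P$ is principal. Proposition \ref{trans} gives $D$ and $M$, and Lemma \ref{push} gives $N\sim p_*M$. Since $Z(P)^{\hat A}\subset Z(N)$, the group $\hat A$ acts ergodically on $X$. It acts trivially on $\tilde G/\overline{\hat AD}$, so $\hat AD$ is dense.

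As $G_1$ is open, it follows that $G_1D=\tilde G$ and that $\hat AD_1$ is dense in $G_1$. The other claims follow because $\hat A$ is central in $G_1$.
\ep

\begin{lemma}\label{normal}
Assume $\dim G>0$. There is a nontrivial closed normal subgroup $A$, which is a torus or a vector group, with the following properties for $\tilde G=\hat A\rtimes G$. For a suitable base point of $X$, the group $H:=D\cap G$ contains $A$, the orbit $G/H$ is open and conull in $X$, and $M$ is equivalent, as an $H$-algebra, to a principal $H/A$-factor. Moreover, one of the following holds:
\begin{enumerate}
\item[(a)] $G^\circ$ centralizes $A$;
\item[(b)] $A$ is a vector group and $p:D\to G$ is an isomorphism;
\item[(c)] $A$ is a vector group, $D=\tilde G$ and $\hat A\subset\tilde G^\infty$.
\end{enumerate}
\end{lemma}
\bp
By Theorem \ref{semisimple}, $G$ has a nontrivial closed connected Abelian normal subgroup. Let $A$ be one of minimal dimension. It is a torus, or a vector group on which $G$ acts irreducibly.

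By Lemma \ref{push}(4), the $G$-algebra $P$ is equivalent to a principal $G/A$-algebra. By Proposition \ref{trans}, the latter is $\Ind_H^GM_1$ for a principal $H/A$-factor $M_1$. Comparing centers, we identify $G/H$ with a conull orbit in $X$, which is open by Sard's theorem. The $G$-algebra which realizes the equivalence has center $L^\infty(G/H)$, so it is induced from $H$. Its fiber at the base point realizes an equivalence between $M$ and $M_1$.

Suppose that (a) fails. Then $\hat A$ is an irreducible real $G$-module with no nonzero $G^\circ$-fixed vector, so $\hat A\subset\tilde G^\infty$. The closed subgroup $D\cap\hat A$ is normalized by the dense subgroup $\hat AD$, so it is $G$-invariant. If it contains some $v\ne0$, it contains the connected set $G^\circ v-v\ne\{0\}$, hence all of $\hat A$. This is case (c).

Suppose now that $D\cap\hat A=0$. We show that $p(D)$ is closed, which gives (b), by a commutator argument going back to Zassenhaus. If it is not closed, there are $(v_n,g_n)\in D$ with $g_n\to e$ and $|v_n|\ge1$. For $g$ near $e$, put $|g|:=|\log g|$. By density of $p(D)$, we can choose finitely many $(w_j,h_j)\in D$ and $c>0$ such that
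$$
c|v|\le\max_j|(h_j-1)v|\le|v|/4\quad\text{for all }v\in\hat A,\qquad|[h_j,g]|\le|g|\quad\text{for all small }g.
$$
We have $[(w_j,h_j),(v,g)]=(v',[h_j,g])$, with $v'=(h_j-1)v+O(|g|(1+|v|))$. So, if $g$ is small and $|v|\ge1$, some $j$ gives $c|v|/2\le|v'|\le|v|/2$. By iteration, we may replace $(v_n,g_n)$ by elements of $D$ with $g_n\to e$ and $c/2\le|v_n|\le1$. A limit point is a nonzero element of $D\cap\hat A$, a contradiction.
\ep

The next lemma will be used to exclude compact directions in $X$.

\begin{lemma}\label{vector}
Consider a dual extension for which $\tilde G^\circ$ centralizes $\hat A$. Let $\Gamma\subset\tilde G$ be a closed subgroup such that $\Gamma^\circ$ is transitive on $X^\circ$, and let $E:=\Gamma\cap D$. Let $T$ be a maximal torus of $\Gamma$ and $C$ an open subgroup of $Z_\Gamma(T)$ which preserves $X^\circ$. Assume that every $t\in T$ is implemented on $P$ by a $C$-invariant unitary of $P$. Then $T\subset E$ and $T\subset I_M$. If moreover $\pi_0(C_E(T))$ is finite for the action on $M$, then $\pi_0(C)$ is finite and $X^\circ$ is a vector group.
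\end{lemma}
\bp
The torus $T$ acts trivially on $Z(P)$, so $T\subset E$. The Lie algebra of $\Gamma$ is the sum of that of $C$ and of its derived algebra. As $\Gamma^\circ$ acts by translations, $C$ is transitive on $X^\circ$. So the part of $P$ over $X^\circ$ is $\Ind_{C\cap E}^CM$. The given unitaries restrict to constant functions, with values in $M^{C\cap E}$, and these values implement $T$ on $M$. Hence $C\cap E$ is an open subgroup of $C_E(T)$. In the exact sequence
$$
\pi_1(C\cap E)\to\pi_1(C)\to\pi_1(X^\circ)\to\pi_0(C\cap E)\to\pi_0(C)\to1,
$$
the first map is onto by (L1). Under the last assumption, $\pi_0(C)$ and $\pi_1(X^\circ)$ are therefore finite. A connected Abelian Lie group with finite fundamental group is a vector group.
\ep

\subsection{Polarizing tori}

In Lemma \ref{normal}, induction on the dimension describes the action of $H$ on $M$, whereas we need the action of the larger group $D$. The following notion is designed to pass to larger groups.

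\begin{definition}
Let $M$ be a $\Gamma$-factor. A torus $S\subset\Gamma$ is \emph{polarizing} if:
\begin{enumerate}
\item $I\cap S$ is dense in $S$, and $M\rtimes S$ is of type I;
\item the center of $M\rtimes S$ is $L^\infty(X_S)$, for an Abelian Lie group $X_S$ on which $\hat S$ acts by a dense group of translations;
\item every translation of $X_S$ is induced by an automorphism of $M\rtimes S$ which commutes with the dual action and extends $\beta_g$ for some $g\in\Gamma^\circ$.
\end{enumerate}
\end{definition}

A polarizing torus remains polarizing for any Lie group which contains $\Gamma^\circ$ and extends its action. The notion is invariant under equivalence. For (3), this is because the extensions of $\beta_g$ in question exist exactly when $[g,S]\subset I$, and then form a single $\hat S$-orbit; so they correspond bijectively under restriction to an invariant corner.

\begin{lemma}\label{rigid}
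Let $M$ be a $\Gamma$-factor with a polarizing torus $S$ such that $[\Gamma,S]\subset I$. Then
$$
(\Ad g-1)(\Ad g'-1)\,{\rm Lie}(\Gamma)\subset\ii,\qquad\forall g,g'\in\Gamma.
$$
\end{lemma}
\bp
Let $\tilde\Gamma$ be the covering given by Lemma \ref{cover} for the trivial $\phi$. Its action on $L^\infty(X_S)$ commutes with a dense group of translations, so it is given by a continuous homomorphism $m:\tilde\Gamma\to X_S$. By (3), $m$ is onto, hence open. So $\hat S\ker m=m^{-1}(m(\hat S))$ is dense in $\tilde\Gamma$, and the image $\Gamma_1$ of $\ker m$ is dense in $\Gamma$.

An element of $\ker m$ fixes the center of the type I algebra $M\rtimes S$, so it is implemented by a unitary $w$. It commutes with the dual action, which therefore multiplies $w$ by central unitaries. The commutator of two such unitaries is then $\hat S$-invariant, so it belongs to $M$. Hence $[\Gamma_1,\Gamma_1]\subset I$.

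Since $X_S$ is Abelian, every $Y\in(\Ad g'-1){\rm Lie}(\Gamma)$ lies in the kernel of $dm$, so $\exp\R Y\subset\Gamma_1$. Lemma \ref{comm} gives $(\Ad g-1)Y\in\ii$ for $g\in\Gamma_1$, and by density for all $g\in\Gamma$.
\ep

\subsection{The structure of principal factors}

\begin{proposition}\label{structure}
Let $N$ be a principal $G$-factor. Let $K$ be a maximal compact subgroup of $G^\circ$, $T\subset K$ a maximal torus and $T_0:=Z(K)^\circ$.
\begin{enumerate}
\item[(A)] We have $G^\infty\subset I$.
\item[(B)] If $T\subset I$, then $N$ is of type I and $\pi_0(C_G(T))$ is finite.
\item[(C)] There is a dual extension for $T_0$ such that $M$ is of type I and $X^\circ$ is a vector group.
\item[(D)] There is a polarizing torus for $N$.
\end{enumerate}
\end{proposition}

We prove the four statements together, by induction on $\dim G$. If $G$ is discrete, $N$ is the range of a normal conditional expectation on the type I factor $N\rtimes G$, so it is of type I. Then $N\rtimes G\cong N\bar\otimes W^*(G,\omega)$, where $W^*(G,\omega)$ is a type I factor with a tracial state. So $G$ is finite, and all the statements hold.

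Assume now that $\dim G>0$. For (A) and (B) we use the data of Lemma \ref{normal}. The induction hypothesis applies to $H/A$. By (L1) and (L2), it has two consequences: \emph{the $H$-factor $M$ has a polarizing torus $S$, and it satisfies statement {\rm(B)}.}

\begin{proof}[Proof of {\rm(A)}]
\emph{Cases {\rm(b)} and {\rm(c)}.} Since $S\subset\overline{I_M}$, Lemma \ref{comm} gives $[D^\circ,S]\subset I_M$. By Lemma \ref{rigid}, applied to $D^\circ$, we get $D^\infty\subset I_M$. In case (b) we are done, since $D\cong G$ and $N\sim M$.

In case (c) we have $M=P$, and both $\hat A$ and $G^\infty$ act on $P$ by inner automorphisms. Let $W$ be generated by the unitaries implementing $\hat A$. Then $W'\cap P=N$, so $W$ is a factor. As the dual action is faithful, the commutator bicharacter of these unitaries is nondegenerate. By the Stone--von Neumann theorem $W$ is of type I, so
\begin{equation}\label{split}
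P=N\bar\otimes W.
\end{equation}
Both tensor factors are $G$-invariant. Hence an element of $G$ is inner on $N$ if and only if it is inner on $P$, and $G^\infty\subset I_N$.

\emph{Case {\rm(a)}.} Here $G_1=\hat A\times G^\circ$, the group $p(D_1)$ is dense in $G^\circ$, and $[\g,\g]\subset\h$. The last inclusion gives $G^\circ=H^\circ Z_{G^\circ}(S)$. Since $[H^\circ,S]\subset I_M$ by Lemma \ref{comm}, we get $[D_1,S]\subset I_M$. By density,
\begin{equation}\label{span}
\g^\infty=\sum_{g\in p(D_1)}(\Ad g-1)\g^\infty.
\end{equation}
So Lemma \ref{rigid}, applied to $D_1$, shows that $G^\infty\subset I_M$.

Let $n\in G^\infty$. As $G^\infty$ is normal in $G_1$, the element $n$ acts on $P=\Ind_{D_1}^{G_1}M$ by a field of inner automorphisms. By measurable selection, it acts as $\Ad w$ for a unitary $w\in P$. Since $n$ commutes with $\hat A$, the dual action multiplies $w$ by central unitaries. An element $l\in D_1$ commutes with $\hat A$ and acts trivially on $Z(P)$. Therefore $\beta_l(w)w^*$ is $\hat A$-invariant, so it belongs to $N$. It implements $[p(l),n]$. By Lemma \ref{comm} and \eqref{span}, we conclude that $G^\infty\subset I_N$.
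\end{proof}

\begin{proof}[Proof of {\rm(B)}]
Let $u:T\to U(N)$ implement the action of $T$, and put $C:=C_G(T)$.

\emph{Case {\rm(a)}.} We have $A\subset C$. So $u_t$ commutes with $\lambda(A)$, implements $t$ on $P$, and is $C$-invariant. If $A$ is a vector group, then $X$ is connected. If $A$ is a torus, then $A\subset T$ and $P=N\bar\otimes\{u_a^*\lambda_a:a\in A\}''$, so that $X=\hat A$ and $C$ acts trivially on $X$. In both cases Lemma \ref{vector} applies with $\Gamma=G$ and $E=H$. Together with (B) for $H$, it shows that $M$ is of type I, that $\pi_0(C)$ is finite and that $X^\circ$ is a vector group. Hence $\hat A\to X$ is onto, and its kernel $F$ is a vector group, possibly trivial. So $p$ is onto with kernel $F$. By Lemma \ref{push}(4), $N$ is equivalent to $M\rtimes F\cong M\bar\otimes W^*(F,\nu)$ for some cocycle $\nu$, and this algebra is of type I.

\emph{Case {\rm(b)}.} We have $N\sim M$ as $H$-algebras. After conjugating $T$, we may assume that it contains a maximal torus $T'$ of $H$. By (B) for $H$, the factor $N$ is of type I and $\pi_0(C_H(T'))$ is finite.

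The group $G$ acts on $X\cong\hat A$ by affine maps. The conull orbit $O=G/H$ is the set of points whose orbit is open, so it is Zariski open. Hence the set $O^{T'}$ of its $T'$-fixed points has finitely many components. At such a point $x$, the map $\g\to T_xX$ is onto and $T'$-equivariant, so it is onto between the $T'$-fixed parts. Thus the components of $O^{T'}$ are the orbits of $Z_{G^\circ}(T')$. The group $C_G(T')$ permutes them, and the stabilizer of the component of the base point is $Z_{G^\circ}(T')\,C_H(T')$. It follows that $C_G(T')$ has finite image in $\pi_0(G)$. Since $C\subset C_G(T')$, we conclude by (L1).

\emph{Case {\rm(c)}.} Here $H=G$ and $M=P=N\bar\otimes W$ by \eqref{split}. The group $G$ acts on $W$ through the affine symplectic group of $\hat A$, which is connected. By (L1), applied to that group, $Z_G(T)$ fixes the unitaries of $W$ which implement $T$. So $T\subset I_M$, and $C_G(T)$ is the same for $M$ and for $N$. The claim follows from (B) for $H$.
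\end{proof}

At this point, (A) and (B) are proved for all Lie groups of dimension at most $\dim G$.

\begin{proof}[Proof of {\rm(C)}]
For $g\in G$, choose $h\in G^\circ$ such that $hg$ normalizes $K$, and let $\phi_g$ be the automorphism of $T_0$ given by conjugation by $hg$. Since $\pi_1(T_0)$ embeds into $\pi_1(K)=\pi_1(G^\circ)$, it is determined by the action of $g$ on $\pi_1(G^\circ)$. So $\phi$ is an action of $\pi_0(G)$. A torus acts trivially on the nilpotent Lie algebra $\g/\g^\infty$, hence $[G^\circ,T_0]\subset G^\infty$. By (A), we get $gtg^{-1}\in\phi_g(t)I$ for $t\in T_0$. Lemma \ref{cover} now gives a dual extension $\tilde G$ acting on $P:=N\rtimes T_0$. As $\hat T_0$ is discrete, $\tilde G^\circ$ centralizes it and is transitive on $X^\circ$.

The map $z\mapsto(z,\Ad\lambda_z)$ identifies $T$ with a maximal torus of $\tilde G$, and $Z_{G^\circ}(T)$ with $C:=Z_{\tilde G^\circ}(T)$. Write $T=T_0T_1$, with $T_1$ a torus of $[K,K]$. Then $T_1\subset G^\infty\subset I$, so $T_1$ is implemented on $N$ by unitaries $u_{t_1}$ fixed by $Z_{G^\circ}(T)$. Hence $t_0t_1\in T$ is implemented on $P$ by the $C$-invariant unitary $\lambda_{t_0}u_{t_1}$. We apply Lemma \ref{vector} with $\Gamma=\tilde G$ and $E=D$. Its first part shows that (B) applies to the principal $D$-factor $M$, where $\dim D\le\dim G$. So $M$ is of type I, and the second part shows that $X^\circ$ is a vector group.
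\end{proof}

\begin{proof}[Proof of {\rm(D)}]
We keep the extension just constructed. The group $D$ acts on $M$ by $\Ad\pi$, for a projective representation $\pi$. Thus $P$ is the algebra of bounded measurable functions $f:G_1\to M$ such that $f(gl)=\pi(l)^*f(g)\pi(l)$ for $l\in D_1$. Let $R\subset\hat T_0$ be the annihilator of $I\cap T_0$.

Call a unitary $w\in N'\cap P$ \emph{homogeneous} if it is an eigenvector of the dual action. Then $w\lambda_t^*\in N$ for some $t\in T_0$, and this forces $t\in I$. So $R$ fixes every homogeneous unitary. The characters of $X$ are homogeneous, hence $R\subset D_1$.

Let $r\in R$. Since $r$ is central in $G_1$, we have $\pi(l)^*\pi(r)\pi(l)=c(l)\pi(r)$ for a continuous character $c$ of $D_1$. By Lemma \ref{dual}, $c$ is trivial on $\overline{[G_1,G_1]}$, so it extends to a character of $G_1$. The unitary $w_r(g):=c(g)\pi(r)$ belongs to $P$ and implements $r$. In particular, it commutes with $N$, and it is homogeneous. So $R$ fixes $w_r$, which means that the $w_r$ commute with each other. As $R$ is free Abelian, its action is implemented by a unitary representation, and $P\rtimes R\cong P\bar\otimes W^*(R)$ is of type I.

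Let $S$ be the identity component of $\overline{I\cap T_0}$. Then $I\cap S$ is dense in $S$, and $R$ has finite index in $S^\perp$. So $P\rtimes S^\perp$ is of type I. By Takesaki duality \cite{Ta}, this algebra is $(N\rtimes S)\bar\otimes B(L^2(T_0/S))$, so $N\rtimes S$ is of type I. Finally, $S$ is $\phi$-invariant, because $I\cap T_0$ is. Lemmas \ref{cover} and \ref{dual}, applied to $S$, give the two other properties of a polarizing torus.
\end{proof}

\subsection{The classification}

We can now prove the theorem announced in the introduction.

\begin{theorem}\label{main}
Let $G$ be a Lie group. If $(L,\omega)$ is a Lie group of central type and $p:L\to G$ is a continuous homomorphism, then
$$
\Ind_pB(\CH_\omega)=\big(L^\infty(G)\bar\otimes B(\CH_\omega)\big)^L
$$
is a $G$-Galois object. Conversely, every $G$-Galois object is isomorphic to one of these. This holds in particular for $W^*(\hat G,\Omega)$, for every dual unitary $2$-cocycle $\Omega$ on $G$. Moreover, $p$ can be chosen so that its kernel is a discrete free Abelian group, of rank at most the dimension of the maximal tori of $G$.
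\end{theorem}
\bp
The first claim follows from (G3) and Lemma \ref{corner}. By Proposition \ref{trans}, a $G$-Galois object is of the form $\Ind_H^GN$, with $N$ a principal $H$-factor. Apply Proposition \ref{structure}(C) to $H$ and put $L:=D$. We get a homomorphism $p:L\to H\subset G$, with kernel $D\cap\hat T_0$, and a principal $L$-factor $M$ of type I. By Lemma \ref{corner} and (G3), $M\sim B(\CH_\omega)$ for a cocycle $\omega$ of central type. Viewing $p$ as a map to $G$, Lemmas \ref{push} and \ref{dual} give $\Ind_H^GN\sim p_*B(\CH_\omega)$. We conclude by Lemma \ref{corner}.
\ep

\begin{remark}
The only choices in this construction are two base points and a maximal compact subgroup, and each is unique up to conjugation. So the triple $(L,p,[\omega])$ obtained in this way, up to isomorphism and conjugation in $G$, is a complete invariant of the Galois object. By (G2), it is also a complete invariant for the cohomology classes of dual cocycles. Triples not obtained by this construction may of course give the same Galois object.
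\end{remark}

\begin{example}\label{torus}
Let $L=\Z\times\T$, with its Heisenberg cocycle, and let $p(n,z):=(e^{2\pi in\theta},z)\in\T^2$, with $\theta$ irrational. Then $\Ind_pB(\ell^2(\Z))$ is generated by two unitaries which commute up to $e^{2\pi i\theta}$. It is a II$_1$ factor, so it cannot be obtained from a closed embedding.
\end{example}

\begin{corollary}\label{rank}
The map $(H,[\omega])\mapsto\Ind_H^GB(\CH_\omega)$ is a bijection from the conjugacy classes of pairs of central type, with $H\subset G$ closed, onto the isomorphism classes of $G$-Galois objects of type I. These are all the Galois objects if and only if $G$ contains no two-dimensional torus.
\end{corollary}
\bp
The first claim follows from Proposition \ref{trans}, Lemma \ref{corner} and (G3). If $\T^2\subset G$, inducing Example \ref{torus} gives a Galois object of type II. Otherwise, apply Proposition \ref{structure}(C) to a principal $H$-factor $N$. The cyclic group $\hat T_0$ has dense image in $X$, and $X^\circ$ is a vector group. So $X$ is discrete, and $p:D\to H$ is onto, with cyclic kernel $F$. Hence $N$ is equivalent to $M\rtimes F\cong M\bar\otimes W^*(F)$, which is of type I.
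\ep

This covers, for instance, $SL_2(\C)$, $SL_3(\R)$, the Poincar\'e group and all simply connected solvable groups.

\subsection{Exponential groups}

A Lie group is \emph{exponential} if its exponential map is a diffeomorphism. Recall from \cite{Dr} that the solutions $r\in\Lambda^2\g$ of the classical Yang--Baxter equation correspond to the pairs $(\h,\varpi)$, where $\h$ is a subalgebra, called the \emph{support} of $r$, and $\varpi=r^{-1}$ is a nondegenerate $2$-cocycle on $\h$.

\begin{corollary}
The isomorphism classes of Galois objects of an exponential Lie group $G$ are in bijection with the $\Ad G$-orbits of solutions $r\in\Lambda^2\g$ of the classical Yang--Baxter equation with unimodular support. In particular, every dual unitary $2$-cocycle on the connected $ax+b$ group is cohomologous to $1$.
\end{corollary}
\bp
The group $G$ has no nontrivial torus, so Corollary \ref{rank} applies. If $(H,\omega)$ is of central type, then $\pi_0(H)$ is finite by Proposition \ref{structure}(B). Since roots are unique in $G$, we get $H=\exp\h$, and so $H^2(H,\T)=H^2(\h,\R)$.

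Given a subalgebra $\h$ and a class in $H^2(\h,\R)$, consider the corresponding central extension. Let $\mathcal A$ be the affine space of linear forms on it which are equal to $1$ on the central generator. The map $\xi\mapsto\varpi_\xi:=\xi([\cdot,\cdot])$ sends $\mathcal A$ equivariantly onto the set of representatives of the class. By the Plancherel theorem of Duflo and Ra\"is \cite{DR}, the twisted group von Neumann algebra is of type I, with center $L^\infty(\mathcal A)^H$. So the class is of central type if and only if $H$ has a conull orbit in $\mathcal A$. The orbit of $\xi$ is open exactly when the polynomial $f(\xi):=\det\varpi_\xi$ does not vanish. This polynomial is semi-invariant, with character $(\det\Ad)^{-2}$.

If $\h$ is unimodular and $f\ne0$, then $f$ is constant on an open orbit, hence constant. So all the orbits are open, and $H$ is transitive on $\mathcal A$.

Conversely, a conull orbit is equal to $\{f\ne0\}$. It is contractible, because coadjoint stabilizers of exponential groups are connected. A nonempty real algebraic set has a nonzero fundamental class modulo $2$ \cite{BH}, so by Alexander duality its complement is not contractible. Hence $H$ is transitive on $\mathcal A$. We finish with an argument of Auslander \cite{Au}. A reductive Levi factor of the Zariski closure of $H$ in the affine group has a fixed point, so the unipotent radical is transitive. The latter fixes the semi-invariant $f$. Thus $f$ is constant and $\h$ is unimodular.

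So a class is of central type if and only if $\h$ is unimodular and some representative is nondegenerate. In that case all its representatives are $H$-conjugate, which gives the bijection. For the connected $ax+b$ group, the support of a nonzero $r$ is the whole Lie algebra, which is not unimodular. The last claim then follows from (G2).
\ep

\end{document}
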